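\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathcal E}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inj}{\operatorname{inj}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{Existence of special holonomy metrics via the spinor flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a unit spinor can be deformed, together with the metric, to a parallel spinor whenever its energy is small and its associated differential forms are $L^2$-close to harmonic forms. Smallness is measured against the local geometry, with a constant that depends only on the dimension. This gives an existence theorem of Joyce's type for all Ricci-flat special holonomy groups at once, without any closedness assumption. Under a logarithmically stronger hypothesis, the spinor flow and the Ricci flow exist for all time and converge. In particular they converge from approximate $G_2$ and $\Spin(7)$ metrics of Joyce and from those of twisted connected sums.
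\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected spin manifold of dimension $n\ge3$, and let $\mc N$ be the space of pairs $\Phi=(g,\varphi)$ of a metric and a unit spinor field. The spinorial energy
$$\E(\Phi)=\frac12\int_M|\nabla^g\varphi|^2\vol_g$$
is critical exactly when $\varphi$ is parallel, and then $g$ is Ricci-flat with special holonomy. Ammann, Weiss and Witt \cite{AWW} introduced its negative gradient flow $\partial_t\Phi=Q(\Phi)$, the spinor flow, in the hope that it would find such metrics. Schiemanowski \cite{Sch} proved convergence in a neighborhood of a given critical point without Killing fields. That result presupposes the metric one is looking for, and it does not say how large the neighborhood is. In this article we give conditions on the initial pair alone under which a parallel spinor exists and the flow finds one.

We say that $\Phi$ is \emph{regular at scale $r$} if
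$$\inj(g)\ge r,\qquad |\nabla^j\Rm|\le r^{-2-j},\qquad|\nabla^j\varphi|\le r^{-j}\qquad(0\le j\le5).$$
The real tensor square $\Theta=\varphi\otimes\varphi$ is a differential form of mixed degree with values in a fixed vector space (Section \ref{sec:square}). For a $G_2$-structure $\phi$, for example, its components are constant combinations of $1$, $\phi$, $*\phi$ and $\vol_g$. Let $\rho(\Phi)$ be the $L^2$ distance from $\Theta$ to the harmonic forms, and put
$$\delta_r(\Phi)^2=\rho(\Phi)^2+r^2\E(\Phi).$$

\begin{thm}\label{thm:A}
There are $\varepsilon,\theta,C>0$, depending only on $n$, with the following property. If $\Phi_0\in\mc N$ is regular at scale $r$ and $\delta=\delta_r(\Phi_0)$ satisfies
$$\delta^2\le\varepsilon r^n,$$
then there is a smooth pair $\bar\Phi=(\bar g,\bar\varphi)\in\mc N$ with $\nabla^{\bar g}\bar\varphi=0$ and
$$\|\bar\Phi-\Phi_0\|_{L^2}\le C\delta,\qquad\|\bar\Phi-\Phi_0\|_{C^0}\le C(\delta r^{-n/2})^\theta .$$
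\end{thm}

The constants do not depend on the topology, volume, diameter or spectrum of $M$. The term $\rho$ cannot be omitted. On the Heisenberg nilmanifold, the coframes $(L\,dx,L\,dy,dz-x\,dy)$ with $L\to\infty$ define pairs that are regular at a fixed scale and have $\E=O(L^{-2})$, although there is no Ricci-flat metric. Products with tori give such examples for every $n$.

To state the result for $G$-structures, let $\omega_1,\dots,\omega_l$ denote the defining forms. These are $\omega,\operatorname{Re}\Omega,\operatorname{Im}\Omega$ for $\SU(m)$, the three K\"ahler forms for $\Sp(k)$, the forms $\phi,*\phi$ for $G_2$, and the Cayley form for $\Spin(7)$. A $G$-structure is called regular at scale $r$ if the corresponding spinor is.

\begin{cor}\label{cor:G}
Let $G$ be $\SU(m)$, $\Sp(k)$, $G_2$ or $\Spin(7)$. There are $\varepsilon,C>0$ depending only on $G$ such that the following holds. If a $G$-structure on a closed $n$-manifold is regular at scale $r$ and
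$$\sigma^2:=\sum_a\Big(\dist_{L^2}(\omega_a,\ker d)^2+r^2\|d\omega_a\|_{L^2}^2\Big)\le\varepsilon r^n,$$
then there is a torsion-free $G$-structure within $L^2$ distance $C\sigma$ of it.
\end{cor}

None of the forms has to be closed. For $\SU(m)$ and $\Sp(k)$ the almost complex structures need not be integrable.

Our second theorem concerns the flows. Let $\mu(g)$ be the smallest positive eigenvalue of the Hodge Laplacian on forms of all degrees.

\begin{thm}\label{thm:B}
There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $\Phi_0=(g_0,\varphi_0)$ be regular at scale $r$, put $\mu=\mu(g_0)$, and assume that
$$\text{\rm(a)}\quad\delta_r(\Phi_0)^2\log\Big(2+\frac1{r^2\mu}\Big)\le\varepsilon r^n\qquad\text{or}\qquad\text{\rm(b)}\quad\E(\Phi_0)\le\varepsilon\mu r^n.$$
Then the spinor flow starting at $\Phi_0$ exists for all time and converges to a pair with parallel spinor. The Ricci flow starting at $g_0$ exists for all time and converges to a metric with a parallel spinor. Both converge exponentially in every $C^k$.
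\end{thm}

Condition (b) holds near any critical point, so the stability theorem for parallel spinors in \cite{Sch} follows, without the hypothesis on Killing fields. Condition (a) is suited to gluing constructions, because it needs only a crude bound on $\mu$. In Section \ref{sec:app} we check it for $G_2$ and $\Spin(7)$ constructions of Joyce and for twisted connected sums. The corresponding compact manifolds with exceptional holonomy are thus limits of both flows. We also deduce a gap theorem for scalar curvature.

The proofs have three ingredients. First, $\E$ is a pointwise quadratic expression in $d\Theta$ and $d{*}\Theta$. Second, a Bianchi identity controls the relevant derivative of this expression by $Q$. Together these give a \L ojasiewicz inequality with universal constants and show that $\E$ is almost convex. Third, we add to the spinor flow a force of strength $1/(1+t)$ that pulls it back towards $\Phi_0$. Almost convexity keeps this \emph{anchored flow} within distance $C\delta$ of $\Phi_0$ while its energy tends to zero. This proves Theorem \ref{thm:A}. For Theorem \ref{thm:B} we remove the force, at the cost of the logarithm. We do not know whether the logarithm is necessary. We use neither Berger's classification, nor the Calabi--Yau theorem, nor the smoothness of the moduli space.

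The closest earlier results are Joyce's existence theorems for closed $G_2$-structures and for $\Spin(7)$-structures \cite{J1,J2,JB}. The idea of comparing the $L^2$ distance to closed forms with the local scale of the metric is his. Chan \cite{Chan} deduced a version for Calabi--Yau threefolds. We know of no earlier theorem of this kind above dimension eight. Joyce's theorems need fewer derivative bounds than ours, and in the $G_2$ case they preserve the cohomology class, which we do not claim. The description of special holonomy by systems of closed forms underlies Goto's deformation theory \cite{Goto}; see also \cite{AKWW}.

For flows, stability near a given solution is proved in \cite{Ses,HM} for the Ricci flow and in \cite{WW,XY,LW} for flows of $G_2$-structures. Lotay and Wei \cite{LW} combine their stability theorem with Joyce's theorem, and they ask for a proof by the Laplacian flow that does not rely on it. Our results are a counterpart for the spinor flow. Short time theory and blow-up criteria for these and related flows are in \cite{AWW,HW,FFLMS}. The anchoring term is the Tikhonov regularization of convex optimization \cite{AC}. Tensoring with a spinor to compare Dirac operators goes back, for parallel spinors, to Wang \cite{W2} and Dai, Wang and Wei \cite{DWW}.

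\section{The universal spinor bundle and the square of a spinor}\label{sec:square}

We follow the conventions of \cite{AWW}, with one extension. The model fibre $\Sigma$ may be any real Clifford module with an inner product for which Clifford multiplication is skew. The standard choice is the spin representation with the real part of its Hermitian product, and direct sums allow us to treat tuples of spinors. Our results hold for every $\Sigma$, with constants depending also on $\Sigma$. For nonstandard $\Sigma$ we assert the existence of the spinor flow in Theorem \ref{thm:B} and do not discuss uniqueness.

The letters $C,c$ and the constants in $O(\cdot)$ depend only on $n$ and $\Sigma$. We write $\|\cdot\|_p$ for $L^p$ norms, $(\cdot,\cdot)$ for the $L^2$ product, $D$ for the Dirac operator, and $e_i$ for a local orthonormal frame.

The pairs $(g,\varphi)$ are the unit sections of the universal spinor bundle. Its Bourguignon--Gauduchon connection gives isometries $\hat B^{g}_{g'}:\Sigma_gM\to\Sigma_{g'}M$ and a splitting $T_\Phi\mc N=\Gamma(\odot^2T^*M)\oplus\Gamma(\varphi^\perp)$. Accordingly $Q=(Q_1,Q_2)$. The variation of $\nabla_X\varphi$ in the direction $(h,\psi)$ is
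\begin{equation}\label{eq:var}
\nabla_X\psi+\frac14\sum_{i\ne j}(\nabla_ih)(X,e_j)\,e_i\cdot e_j\cdot\varphi,
\end{equation}
see \cite{BG} and \cite[Lemma 4.12]{AWW}. Put
$$V=\sum_j\langle D\varphi,e_j\cdot\varphi\rangle e_j,\qquad\chi_k=\sum_ie_i\cdot\nabla^2_{i,k}\varphi .$$
Thus $\chi$ is the twisted Dirac operator of $T^*M\otimes\Sigma_gM$ applied to $\nabla\varphi$. The first Bianchi identity gives
\begin{equation}\label{eq:bianchi}
\chi_k=\nabla_kD\varphi+\tfrac12\Ric(e_k)\cdot\varphi,\qquad D^2=\nabla^*\nabla+\tfrac14\scal .
\end{equation}

The formula for $Q_1$ in the next lemma is due to He and Wang \cite{HW}.

\begin{lemma}\label{lem:Q}
We have $Q_2=-\nabla^*\nabla\varphi+|\nabla\varphi|^2\varphi$ and
\begin{equation}\label{eq:Q1}
Q_1+N_1=-\tfrac18(\Ric+\mc L_Vg),
\end{equation}
where $N_1$ is a natural quadratic expression in $\nabla\varphi$ with coefficients polynomial in $\varphi$. Moreover
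\begin{gather}
|D^2\varphi|\le C(|Q|+|\nabla\varphi|^2),\qquad|\chi|\le C(|Q|+|\nabla\varphi|^2+|\nabla D\varphi|),\label{eq:pointwise}\\
\|\chi\|_2\le C\big(\|Q\|_2+\|\nabla\varphi\|_4^2\big).\label{eq:chi}
\end{gather}
\end{lemma}

\begin{proof}
The formula for $Q_2$ follows directly from \eqref{eq:var}. Write $\equiv$ for equality up to terms quadratic in $\nabla\varphi$. Since $|\varphi|=1$, we have $\langle\nabla^2_{j,k}\varphi,\varphi\rangle\equiv0$. Integrating \eqref{eq:var} by parts, and symmetrizing in $j,k$, we find
$$Q_1(e_j,e_k)\equiv\tfrac14\operatorname{sym}\sum_{i\ne j}\langle\nabla^2_{i,k}\varphi,e_i\cdot e_j\cdot\varphi\rangle\equiv-\tfrac14\operatorname{sym}\langle\chi_k,e_j\cdot\varphi\rangle .$$
The spinors $e_j\cdot\varphi$ are orthonormal, so \eqref{eq:bianchi} gives \eqref{eq:Q1}.

Next, $\operatorname{div}V\equiv-\langle D^2\varphi,\varphi\rangle\equiv-\frac14\scal$. Hence $\tr Q_1\equiv-\frac1{16}\scal$, and so $|\scal|\le C(|Q|+|\nabla\varphi|^2)$. With the formula for $Q_2$ this bounds $D^2\varphi$. Since $|\nabla V|\le C(|\nabla D\varphi|+|\nabla\varphi|^2)$, equation \eqref{eq:Q1} bounds $\Ric$, and \eqref{eq:bianchi} then bounds $\chi$. Finally,
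$$\|\nabla D\varphi\|_2^2=\|D^2\varphi\|_2^2-\frac14\int_M\scal\,|D\varphi|^2\le C\int_M(|Q|+|\nabla\varphi|^2)^2,$$
which proves \eqref{eq:chi}.
\end{proof}

We recall how bispinors are identified with forms; compare \cite{LM}. Embed $\Sigma$ as the first summand of $\hat\Sigma=\Sigma\oplus\Sigma$, with $X\cdot(a,b)=(X\cdot a,-X\cdot b)$, and let $\gamma(a,b)=(b,a)$. On $W=\hat\Sigma\otimes_\R\hat\Sigma$ consider
$$c_i=e_i\otimes1,\qquad\tilde c_i=1\otimes e_i,\qquad\tau=\gamma\otimes\gamma .$$
The $c_i$ commute with the $\tilde c_j$, and the orthogonal involution $\tau$ anticommutes with both. Hence $a_i=\frac12(\tilde c_i\tau-c_i)$ and its adjoint $a_i^*=\frac12(\tilde c_i\tau+c_i)$ satisfy
$$a_ia_j+a_ja_i=0,\qquad a_ia_j^*+a_j^*a_i=\delta_{ij}.$$
It follows that $W\cong\Lambda^*\R^n\otimes Z$ isometrically, where $Z=\bigcap_i\ker a_i$ and $a_i^*=e_i\wedge$. For $i\neq j$, the element $\frac12e_ie_j$ of $\mathfrak{spin}(n)$ acts by $\frac12(c_ic_j+\tilde c_i\tilde c_j)=a_j^*a_i-a_i^*a_j$. This is the standard action on $\Lambda^*\R^n$, tensored with the identity of $Z$. The bundle associated with $W$ is therefore $\Lambda^*T^*M\otimes Z$ with the Levi-Civita connection, and
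$$\sum_ic_i\nabla_i=d+d^*,\qquad\sum_i\tilde c_i\nabla_i=(d-d^*)\tau=-\tau(d-d^*).$$

In this way $\Theta=\varphi\otimes\varphi$ is a $Z$-valued form. We put
$$F(\Phi)=(\Theta,*_g\Theta),\qquad\Psi=\sum_i\nabla_i\varphi\otimes e_i\cdot\varphi .$$
The pair $F(\Phi)$ is a section of a vector bundle that does not depend on $\Phi$, and its value at $x$ is a smooth function of $\Phi(x)$. By the Hodge decomposition,
\begin{equation}\label{eq:rho}
\rho(\Phi)=\dist_{L^2(g)}\big(F(\Phi),\ker d\big).
\end{equation}
Because $d^*=\pm{*}d{*}$, there is a bundle map $J_g$, depending pointwise on $g$, such that
$$J_g\,df=-\tau\big(df_1-d^*({*}^{-1}f_2)\big)\qquad\text{for every pair }f=(f_1,f_2).$$

\begin{lemma}\label{lem:square}
For all $\Phi\in\mc N$, all $v\in T_\Phi\mc N$ and all pairs $f$ of $Z$-valued forms,
\begin{align}
2\E(\Phi)&=(\Psi,J_g\,dF(\Phi)),\label{eq:E}\\
-(Q,v)&=(\Psi,J_g\,d(F'(\Phi)v))+O\big(\|v\|_\infty\E(\Phi)\big),\label{eq:dE}\\
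|(\Psi,J_g\,df)|&\le C\big(\|Q\|_2+\|\nabla\varphi\|_4^2\big)\|f\|_2.\label{eq:key}
\end{align}
\end{lemma}

\begin{proof}
We have
$$J_g\,dF=\sum_i\tilde c_i\nabla_i\Theta=\Psi+\varphi\otimes D\varphi .$$
Let $\Pi_\Phi$ be the pointwise orthogonal projection onto $\varphi^\perp\otimes(TM\cdot\varphi)$. Since $\nabla_i\varphi\perp\varphi$, we obtain $\Psi=\Pi_\Phi J_g\,dF$. Also $|\Psi|=|\nabla\varphi|$. This proves \eqref{eq:E} and shows that
\begin{equation}\label{eq:Eforms}
\E(\Phi)=\frac12\int_M|\Pi_\Phi J_g\,dF(\Phi)|_g^2\vol_g .
\end{equation}
Differentiate \eqref{eq:Eforms} in the direction $v$. The variation of $F$ gives the first term in \eqref{eq:dE}. The projection, $J_g$, the norm and the volume form depend pointwise on $\Phi$, and $|dF|\le C|\nabla\varphi|$. Their variations give the error term.

For \eqref{eq:key}, integration by parts yields
$$|(\Psi,J_g\,df)|\le\big(\|d\Psi\|_2^2+\|d^*\Psi\|_2^2\big)^{1/2}\|f\|_2=\|(d+d^*)\Psi\|_2\,\|f\|_2 .$$
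On the other hand,
$$(d+d^*)\Psi=\sum_jc_j\nabla_j\Psi=\sum_k\chi_k\otimes e_k\cdot\varphi+O(|\nabla\varphi|^2).$$
Now apply \eqref{eq:chi}.
\end{proof}

\section{Diffeomorphism invariance and the anchored flow}

The Lie derivative of $\Phi$ along a vector field $X$ is
$$\lambda_\Phi^*X=\big(\mc L_Xg,\ \nabla_X\varphi-\tfrac14dX^\flat\cdot\varphi\big).$$
Let $\lambda_\Phi$ be its formal adjoint. Since $\E$ is invariant under spin diffeomorphisms, $\lambda_\Phi Q(\Phi)=0$.

Fix $\Phi_0=(g_0,\varphi_0)$. For small sections $u=(h,\psi)$ of $\odot^2T^*M\oplus\varphi_0^\perp$ put
$$\Xi(u)=\Big(g_0+h,\ \hat B^{g_0}_{g_0+h}\frac{\varphi_0+\psi}{|\varphi_0+\psi|}\Big).$$
This is a chart of $\mc N$ with $\Xi'(0)=\operatorname{id}$. In Theorem \ref{thm:A}, $\|\bar\Phi-\Phi_0\|$ means $\|\Xi^{-1}(\bar\Phi)\|$. In this chart the $L^2$ metric of $\mc N$ is $\int_M\langle\Gamma(u)\,\cdot,\cdot\rangle\vol_{g_0}$, where the endomorphism $\Gamma(u)$ depends pointwise on $u$ and $\Gamma(0)=\operatorname{id}$.

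Choose a small smooth section $\bar u$, the \emph{anchor}, and let $\bar\Phi=\Xi(\bar u)$. For $\Phi=\Xi(u)$ put
$$w=u-\bar u,\qquad\mc P(\Phi)=\frac12\int_M\langle\Gamma(\bar u)w,w\rangle\vol_{g_0}.$$
The $L^2$ gradient of $\mc P$ is
\begin{equation}\label{eq:v}
v=\Xi'(u)\Gamma(u)^{-1}\Gamma(\bar u)w=\Xi'(u)\big(w+O(|w|^2)\big).
\end{equation}
With $N=(N_1,0)$ from \eqref{eq:Q1}, we consider the equation
\begin{equation}\label{eq:flow}
\partial_t\Phi=Q+\nu N-\lambda_\Phi^*\lambda_\Phi v-\kappa v,\qquad\Phi|_{t=0}=\Phi_0,
\end{equation}
in three cases.
\begin{itemize}
\item $\kappa=1/(1+t)$ and $\nu=0$. This is the \emph{anchored flow}.
\item $\kappa=\nu=0$. Pulling back by the flow of the vector field $\lambda_\Phi v$ gives the spinor flow.
\item $\kappa=0$ and $\nu=1$. By \eqref{eq:Q1}, pulling back by the flow of $\lambda_\Phi v+\frac18V$ gives $\partial_tg=-\frac18\Ric$. This is the Ricci flow up to a constant rescaling of time.
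\end{itemize}
The term $\lambda_\Phi^*\lambda_\Phi v$ is a version of DeTurck's trick. Along \eqref{eq:flow} we have
\begin{align}
\E'&=-\|Q\|_2^2-\nu(Q,N)+\kappa(Q,v),\label{eq:Edot}\\
\mc P'&=(Q,v)+\nu(N,v)-\|\lambda_\Phi v\|_2^2-\kappa\|v\|_2^2.\label{eq:Pdot}
\end{align}

\begin{lemma}\label{lem:symbol}
If $|u|$ and $|\bar u|$ are less than a universal constant, then \eqref{eq:flow} is a uniformly strongly parabolic quasilinear system for $u$. Its leading coefficients involve no derivatives of $u$ or $\bar u$.
\end{lemma}

\begin{proof}
The last claim holds because $\E$ is quadratic in first derivatives and $v$ is a pointwise function of $u$ and $\bar u$. For a unit covector $\xi$, the symbols of \eqref{eq:var} and of $\lambda^*_\Phi$ are
$$p(h,\psi)(Y)=\xi(Y)\psi+\tfrac14(\xi\wedge h(Y))\cdot\varphi,\qquad\ell(X)=\big(\xi\otimes X+X\otimes\xi,-\tfrac14(\xi\wedge X)\cdot\varphi\big).$$
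At $u=\bar u=0$ the leading coefficient of \eqref{eq:flow}, evaluated on $\xi$, is $p^*p+\ell\ell^*$. Note that $p\ell=0$. Suppose $p(h,\psi)=0$. Then $\xi\wedge h(Y)=0$ for all $Y\perp\xi$, so $h=\xi\otimes X+X\otimes\xi$ for some $X$. Subtracting $\ell(X)$ leaves an element $(0,\psi')$ of $\ker p$, and this forces $\psi'=0$. Hence $\ker p=\operatorname{im}\ell$, and $p^*p+\ell\ell^*$ is positive definite. Uniformity follows because the unit spheres of covectors and spinors are compact.
\end{proof}

\section{Analytical setup}

Our statements are scale invariant, so from now on $r=1$ and $\delta=\delta_1(\Phi_0)$. In normal coordinates on balls of a fixed radius, and in the associated frames, $g_0$ and $\varphi_0$ have uniformly bounded $C^5$ norms. We cover $M$ by such charts, with uniformly bounded overlap, and use them to define H\"older norms for a fixed exponent $\alpha\in(0,1)$. Interpolation in each chart gives $\theta>0$ such that, for $k\le2$,
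\begin{equation}\label{eq:interp}
\|s\|_{C^{k+1}}\le\Lambda,\quad\|s\|_2\le1\qquad\Longrightarrow\qquad\|s\|_{C^k}\le C(\Lambda)\|s\|_2^\theta .
\end{equation}

We work in the set
$$\mc U=\{u:\|u\|_{C^2}<\eta,\ \|u\|_2<\eta\}.$$
The constant $\eta>0$ will be chosen small depending on the universal constants $C$, which do not depend on $\eta$. After that, $\delta$ is required to be small depending on $\eta$. For $u\in\mc U$ the norms defined by $g$ and by $g_0$ are uniformly equivalent. By \eqref{eq:interp} we may assume $\|\nabla\varphi_0\|_{C^1}\le\eta$ and $\delta\le\eta$. Together with \eqref{eq:rho}, this gives
\begin{equation}\label{eq:small}
\|\nabla\varphi\|_\infty+\|Q(\Phi)\|_\infty+\rho(\Phi)\le C\eta\qquad\text{for }\Phi\in\Xi(\mc U).
\end{equation}

By Lemma \ref{lem:symbol}, equation \eqref{eq:flow} has a smooth solution for a short time. We use the local Schauder estimates for strongly parabolic systems, both in the interior and up to the initial time \cite[Chapter VII]{LSU}.

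\begin{lemma}\label{lem:reg}
Let $\bar u\in\mc U$ with $\|\bar u\|_{C^{3,\alpha}}\le\Lambda$. Let $[0,T)$ be the maximal interval on which the solution of \eqref{eq:flow} exists and lies in $\mc U$.
\begin{enumerate}
\item We have $\|u(t)\|_{C^{3,\alpha}}\le C(\Lambda)$ on $[0,T)$. Every $C^k$ norm of $u(t)$ is bounded on $[0,T)$, by a constant that may depend on $k$, $\Phi_0$ and $\bar u$.
\item If $\|u(t)\|_2\le C'\delta$ on $[0,T)$, and $\delta$ is small in terms of $C'$, $\Lambda$ and $\eta$, then $T=\infty$.
\item If $\bar\varphi$ is parallel and $\kappa=0$, then for $1\le t<T$
$$\|w(t)\|_\infty\le C(\Lambda)\sup_{t-1\le s\le t}\|w(s)\|_2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
In each chart the equation has the form
$$\partial_tu=a^{ij}(x,u,\bar u)\partial_i\partial_ju+b(x,t,u,\partial u,\bar u,\partial\bar u,\partial^2\bar u).$$
The dependence on $x$ involves at most two derivatives of $g_0$ and $\varphi_0$. On $\mc U$ the right hand side is bounded. So $u$ is Lipschitz in time, and by interpolation $\partial u$ is $\frac12$-H\"older in time. Thus $a^{ij}$ and $b$ are bounded in $C^{\alpha,\alpha/2}$. Since $u(0)=0$, the Schauder estimates bound $u$ in $C^{2+\alpha,1+\alpha/2}$ on every time interval of length at most one. Differentiating the equation once in $x$ and applying them again gives the $C^{3,\alpha}$ bound. Further differentiation gives the remaining bounds in (1).

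In the situation of (2), part (1) and \eqref{eq:interp} show that $\|u\|_{C^2}$ and $\|u\|_2$ stay below $\eta/2$. If $T$ were finite, then $u$ would extend smoothly to $t=T$ with $u(T)\in\mc U$, and hence beyond $T$.

In the situation of (3), $\bar u$ is a stationary solution. Subtracting its equation from that of $u$, we see that $w$ solves a homogeneous linear strongly parabolic system with coefficients bounded in $C^{\alpha,\alpha/2}$. The claim is the standard interior estimate for such a system.
\end{proof}

We will only use $\Lambda=0$ and $\Lambda=C(0)$, so all these constants are universal.

\begin{lemma}\label{lem:L4}
On $\Xi(\mc U)$ we have $\|\nabla\varphi\|_4^2\le C\E+C\eta\|Q\|_2$.
\end{lemma}

\begin{proof}
Let $\mc D$ be the Dirac operator of $g$ on $\Sigma_gM$ or on $T^*M\otimes\Sigma_gM$. Summing the interior $L^4$ estimates over the charts gives $\|\nabla s\|_4\le C(\|\mc Ds\|_4+\|s\|_4)$. Apply this first to $s=D\varphi$ and then to $s=\nabla\varphi$. By \eqref{eq:pointwise} and the bound on $\|\nabla\varphi\|_\infty$,
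$$\|\nabla^2\varphi\|_4\le C(\|Q\|_4+\|\nabla\varphi\|_4).$$
On a ball, $\|s\|_4\le\beta\|\nabla s\|_4+C_\beta\|s\|_2$ for every $\beta>0$. The same inequality holds on $M$, as one sees by summing fourth powers over the charts and using $\sum x_i^4\le(\sum x_i^2)^2$. With $s=\nabla\varphi$ and $\beta$ small we obtain $\|\nabla\varphi\|_4\le C(\|Q\|_4+\|\nabla\varphi\|_2)$. Finally, $\|Q\|_4^2\le\|Q\|_\infty\|Q\|_2\le C\eta\|Q\|_2$ by \eqref{eq:small}.
\end{proof}

\section{The \L ojasiewicz inequality and a convexity estimate}

Our first inequality needs no assumption on the geometry.

\begin{prop}\label{prop:loj}
Every $\Phi\in\mc N$ satisfies
$$\E\le C\rho\,\big(\|Q\|_2+\|\nabla\varphi\|_4^2\big),\qquad\mu(g)\rho^2\le C\E .$$
\end{prop}

\begin{proof}
By \eqref{eq:rho} there is a closed pair $A$ with $\|F(\Phi)-A\|_2=\rho$. Then $2\E=(\Psi,J_g\,d(F(\Phi)-A))$ by \eqref{eq:E}, and \eqref{eq:key} gives the first inequality. The second follows from $\mu\rho^2\le\|(d+d^*)\Theta\|_2^2$ and $|\nabla\Theta|\le C|\nabla\varphi|$.
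\end{proof}

We have $\mu(g)=\inf\|d\omega\|_2^2/\dist_{L^2}(\omega,\ker d)^2$, where the infimum is over forms that are not closed. As Dodziuk observed \cite{Dod}, it follows that for $K\geq1$
\begin{equation}\label{eq:dodziuk}
K^{-1}g\le g'\le Kg\qquad\Longrightarrow\qquad\mu(g')\ge K^{-C}\mu(g).
\end{equation}

\begin{cor}\label{cor:loj}
If $\eta$ is small, then on $\Xi(\mc U)$
$$\|\nabla\varphi\|_4^2\le C\eta\|Q\|_2,\qquad\mu(g_0)\,\E\le C\|Q\|_2^2 .$$
\end{cor}

\begin{proof}
Proposition \ref{prop:loj}, Lemma \ref{lem:L4} and \eqref{eq:small} give $\E\le C\eta(\|Q\|_2+\E)$. Hence $\E\le C\eta\|Q\|_2$, and Lemma \ref{lem:L4} gives the first claim. Now Proposition \ref{prop:loj} yields $\E\le C\rho\|Q\|_2\le C(\E/\mu(g))^{1/2}\|Q\|_2$. By \eqref{eq:dodziuk} this is the second claim.
\end{proof}

The next estimate is the center of the argument. It says that the flow moves towards any nearby pair whose forms are almost closed, and it does not involve $\mu$.

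\begin{prop}\label{prop:convex}
If $\eta$ is small, then for $u,\bar u\in\mc U$
$$(Q(\Phi),v)\le-\E(\Phi)+C\|Q(\Phi)\|_2\big(\rho(\bar\Phi)+\|w\|_\infty\|w\|_2\big).$$
\end{prop}

\begin{proof}
Choose a closed pair $A$ with $\|F(\bar\Phi)-A\|_{L^2(\bar g)}=\rho(\bar\Phi)$, and put
$$f=F(\Phi)-F'(\Phi)v-A .$$
Taylor's formula in each fibre and \eqref{eq:v} give $f=F(\bar\Phi)-A+O(|w|^2)$. Hence $\|f\|_2\le C(\rho(\bar\Phi)+\|w\|_\infty\|w\|_2)$. Subtract \eqref{eq:dE} from \eqref{eq:E} and use $dA=0$ to get
$$2\E+(Q,v)\le(\Psi,J_g\,df)+C\eta\,\E .$$
By \eqref{eq:key} and Corollary \ref{cor:loj}, the first term on the right is at most $C\|Q\|_2\|f\|_2$. The claim follows once $C\eta\le1$.
\end{proof}

\section{Existence of parallel spinors}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $\bar u=0$ and consider the anchored flow on the interval $[0,T)$ of Lemma \ref{lem:reg}. Put
$$s=1+t,\qquad q=\|Q\|_2,\qquad H=s\E+\mc P .$$
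By \eqref{eq:v} we have $\|v\|_2^2=(2+O(\eta))\mc P$. Since $\rho(\Phi_0)\le\delta$, Proposition \ref{prop:convex} reads
$$(Q,v)\le-\E+Cq(\delta+\eta\|v\|_2).$$
Using \eqref{eq:Edot} and \eqref{eq:Pdot} with $\kappa=1/s$ and $\nu=0$, we compute
\begin{align*}
H'&\le\E-sq^2+2(Q,v)-\frac{\|v\|_2^2}s\\
&\le-\E-sq^2+Cq(\delta+\eta\|v\|_2)-\frac{\|v\|_2^2}s\\
&\le-\E-(1-C\eta^2)\frac{\|v\|_2^2}s+\frac{C\delta^2}s .
\end{align*}
For small $\eta$ this gives $sH'\le-H+C\delta^2$. As $H(0)=\E(\Phi_0)\le\delta^2$, we conclude that $H\le C\delta^2$. In other words,
$$\|u(t)\|_2\le C\delta,\qquad\E(\Phi_t)\le\frac{C\delta^2}{1+t}\qquad(0\le t<T).$$

By Lemma \ref{lem:reg}(2), $T=\infty$ if $\varepsilon$ is small. By Lemma \ref{lem:reg}(1), there are times $t_i\to\infty$ such that $u(t_i)$ converges smoothly to a section $u_\infty$. The pair $\Xi(u_\infty)$ has zero energy, so its spinor is parallel. Moreover
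\begin{equation}\label{eq:limit}
\|u_\infty\|_2\le C\delta,\qquad\|u_\infty\|_{C^{3,\alpha}}\le C,\qquad\|u_\infty\|_{C^2}\le C\delta^\theta,
\end{equation}
where the last bound comes from \eqref{eq:interp}.
\end{proof}

\section{Smooth convergence of the flows}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Test functions supported in two disjoint balls show that $\mu\le C$. So in case (b), Proposition \ref{prop:loj} gives $\delta^2\le C\E(\Phi_0)/\mu\le C\varepsilon$. In case (a) we also have $\delta^2\le C\varepsilon$. We may assume $\delta>0$. Take as anchor the section $\bar u=u_\infty$ from \eqref{eq:limit}, so that $\rho(\bar\Phi)=0$. Solve \eqref{eq:flow} with $\kappa=0$ and $\nu\in\{0,1\}$ on the interval $[0,T)$ of Lemma \ref{lem:reg}, and write $q=\|Q\|_2$.

\emph{Step 1: differential inequalities.} Corollary \ref{cor:loj} gives $\|N\|_2\le C\eta q$. Also $|(N,v)|\le C\eta\E$. Hence \eqref{eq:Edot}, \eqref{eq:Pdot}, Corollary \ref{cor:loj} and Proposition \ref{prop:convex} imply
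\begin{equation}\label{eq:ode}
\E'\le-\tfrac12q^2\le-c\mu\E,\qquad\mc P'\le-\tfrac12\E+Cq\|w\|_\infty\|w\|_2 .
\end{equation}
Fix $t_*<T$ and put
$$m=\sup_{[0,t_*]}\|w\|_2,\qquad I=\int_0^{t_*}\E\,dt .$$
All time integrals below are restricted to $[0,t_*]$. We integrate the inequality for $\mc P$. On $[0,1]$ we use $\|w\|_\infty\le C\eta$ and $\int_0^1q\le(2\E(\Phi_0))^{1/2}\le C\delta$. For $t\ge1$ we use $\|w\|_\infty\le Cm$, from Lemma \ref{lem:reg}(3). Since $\mc P(\Phi_0)\le C\delta^2$, we obtain $m^2+I\le C\delta^2+C\delta m+Cm^2\int_{t\ge1}q$. Therefore
\begin{equation}\label{eq:boot}
m^2+I\le C_1\delta^2+C_1m^2\int_{t\ge1}q\,dt
\end{equation}
for a universal constant $C_1$.

\emph{Step 2: the length of the path.} From \eqref{eq:ode} and $q\ge c(\mu\E)^{1/2}$ we get $(\E^{1/2})'\le-c\mu^{1/2}q$ as long as $\E>0$. If $\E$ reaches zero, then $q$ vanishes from that time on. In either case
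\begin{equation}\label{eq:tail}
\int_{t\ge t_1}q\,dt\le C\big(\E(\Phi_{t_1})/\mu\big)^{1/2}\qquad(0\le t_1\le t_*).
\end{equation}
In case (b) we take $t_1=0$ and find $\int q\le C\varepsilon^{1/2}$.

In case (a) let $t_1=2+1/\mu$. Since $\E$ is nonincreasing, $t\,\E(\Phi_t)\le I$. So the integral of $q$ over $t\ge t_1$ is at most $CI^{1/2}$ by \eqref{eq:tail}. Furthermore
$$\int_0^{t_*}tq^2\,dt\le-2\int_0^{t_*}t\,\E'\,dt\le2I .$$
By the Cauchy--Schwarz inequality, the integral of $q$ over $1\le t\le t_1$ is at most $(2I\log t_1)^{1/2}$. Altogether
$$\int_{t\ge1}q\,dt\le C(I\log t_1)^{1/2}.$$

\emph{Step 3: long time existence.} Suppose that $m^2+I\le3C_1\delta^2$, which is true for $t_*=0$. In both cases Step 2 gives $\int_{t\ge1}q\le C\varepsilon^{1/2}$. For small $\varepsilon$, inequality \eqref{eq:boot} then improves the assumption to $m^2+I\le2C_1\delta^2$. By continuity, this bound holds for all $t_*<T$. Hence $\|u\|_2\le C\delta$ on $[0,T)$, and $T=\infty$ by Lemma \ref{lem:reg}(2). From \eqref{eq:interp} we also obtain
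\begin{equation}\label{eq:stay}
\|u(t)\|_{C^0}\le C\delta^\theta\qquad\text{for all }t\ge0 .
\end{equation}

\emph{Step 4: convergence.} By \eqref{eq:ode}, $\E$ decays exponentially. By Lemma \ref{lem:reg}(1), all $C^k$ norms of $u$ stay bounded. Interpolation shows that $\|\nabla^j\varphi_t\|_\infty$ decays exponentially for every $j\ge1$. These quantities are invariant under diffeomorphisms. They therefore decay in the same way for the pulled back solutions described after \eqref{eq:flow}.

The velocities of those solutions are $Q$ and $Q+N+\frac18\lambda_\Phi^*V$, respectively. By Lemma \ref{lem:Q} and \eqref{eq:bianchi}, they are natural expressions in $\varphi$, $\nabla\varphi$ and $\nabla^2\varphi$ that vanish when the last two do. So the velocities and all their covariant derivatives decay exponentially. Integrating in time as in \cite[Sections 14 and 17]{Ham}, we conclude that the pulled back solutions converge exponentially in every $C^k$. The limits have zero energy. By the uniqueness theorems of \cite{AWW} and \cite{Ham}, these solutions are the spinor flow of $\Phi_0$ and, after rescaling time, the Ricci flow of $g_0$.
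\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:G}]
Let $r=1$. The group $G$ is simply connected and so lifts to $\Spin(n)$. There it is the stabilizer of a unit vector in a Clifford module; see \cite{W1,LM}. For $\SU(m)$ this vector is a pure spinor, for $G_2$ and $\Spin(7)$ it is a real spinor, and for $\Sp(k)$ one can take a pair of spinors. Let $\mc O$ be its orbit. Then $G$-structures correspond to pairs $\Phi$ whose spinor takes values in $\mc O$, and torsion-free structures correspond to parallel spinors.

The components of $F(\Phi)$ are $G$-invariant forms. By classical invariant theory, the defining forms generate the algebra of invariant forms. Hence $F(\Phi)=P(\omega_1,\dots,\omega_l)$ for a fixed polynomial $P$, and \eqref{eq:Eforms} gives $\E\le C\sum_a\|d\omega_a\|_2^2$. Let $\beta_a$ be the coexact part of $\omega_a$. Then $\|\beta_a\|_2\le\sigma$ and $(d+d^*)\beta_a=d\omega_a$. Elliptic estimates give $\|\beta_a\|_\infty\le C$. So $P(\omega_1-\beta_1,\dots,\omega_l-\beta_l)$ is closed and lies within $L^2$ distance $C\sigma$ of $F(\Phi)$. Thus $\delta\le C\sigma$, and Theorem \ref{thm:A} applies.

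The resulting parallel spinor $\bar\varphi$ takes values in a small tubular neighborhood of $\mc O$. The nearest point projection onto $\mc O$ is $\Spin(n)$-equivariant, so it maps $\bar\varphi$ to a parallel spinor with values in $\mc O$. It moves $\bar\varphi$ pointwise by at most $C|u_\infty|$, which gives the $L^2$ estimate.
\end{proof}

\begin{cor}\label{cor:glue}
Let $G$ be as in Corollary \ref{cor:G}. Let $\Phi_s$, $s>0$, be $G$-structures on $M$ that are regular at scales $r_s$. Suppose that there are $a,b>0$ and a metric $g_*$ such that, as $s\to0$,
$$\delta_{r_s}(\Phi_s)^2=O(s^ar_s^n),\qquad s^bg_*\le r_s^{-2}g_s\le s^{-b}g_* .$$
Then for small $s$ the spinor flow of $\Phi_s$ and the Ricci flow of $g_s$ converge, and the limit metrics have holonomy contained in $G$.
\end{cor}

\begin{proof}
By \eqref{eq:dodziuk}, $r_s^2\mu(g_s)\ge s^{Cb}\mu(g_*)$. The logarithm in condition (a) is therefore $O(\log(1/s))$, and (a) holds for small $s$. By \eqref{eq:stay}, the spinor stays close to $\mc O$, and this property is invariant under diffeomorphisms. So we can project the limit spinor onto $\mc O$ as above.
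\end{proof}

Here are three families to which this applies. In each of them the gluing regions can be identified by a radial reparametrization with polynomial distortion, which gives the comparison with $g_*$. We use only the approximate structures, and not the perturbation theorems of the cited papers.

\begin{enumerate}
\item \emph{Joyce's first $G_2$-manifolds} \cite{J1}. Eguchi--Hanson spaces of scale $s$ are glued into $T^7/\Gamma$ at a fixed radius. The structure is regular at scale $cs$, the form $\phi_s$ is closed, and $*\phi_s$ differs from a closed form by $O(s^4)$ in $C^1$. Hence $\delta^2=O(s^8)=O(s\,r_s^7)$.

\item \emph{$\Spin(7)$-manifolds from Calabi--Yau orbifolds} \cite{J3}. Near a singular point, the orbifold structure differs from the flat one by $O(|x|^2)$. The ALE structure of scale $s$ differs from it by $O(s^8|x|^{-8})$. Glue at radius $s^{4/5}$, so that the structure is regular at scale $cs$. The Cayley form is then closed up to an error of size $O(s^{8/5})$, with derivative $O(s^{4/5})$, supported in a region of volume $O(s^{32/5})$. Hence $\delta^2=O(s^{48/5})=O(s^{8/5}r_s^8)$.

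\item \emph{Twisted connected sums} \cite{Kov,CHNP}. For neck length $1/s$, the structure is regular at a fixed scale and its energy is $O(e^{-c/s})$. By \eqref{eq:dodziuk}, $1/\mu$ grows at most polynomially in $1/s$. So $\delta$ is exponentially small by Proposition \ref{prop:loj}.
\end{enumerate}

The holonomy of the limit is all of $G_2$ if $\pi_1(M)$ is finite, and all of $\Spin(7)$ if $M$ is simply connected with $\hat A(M)=1$; see \cite{JB}.

Finally, we give a statement whose hypotheses involve only the metric. By work of Lichnerowicz and Hitchin \cite{Hit}, a metric with $\scal\ge0$ on a spin manifold with nonzero $\alpha$-invariant has a parallel spinor. The following is a quantitative form of this fact. We write $\scal_-=\max(-\scal,0)$.

\begin{cor}
There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $M$ have nonzero $\alpha$-invariant, for instance $\hat A(M)\ne0$. Suppose that $\inj(g)\ge r$, that $|\nabla^j\Rm|\le r^{-2-j}$ for $0\le j\le6$, and that
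$$\int_M\scal_-\vol_g\le\varepsilon\,\mu(g)\,r^n .$$
Then the Ricci flow starting at $g$ exists for all time and converges to a metric with a parallel spinor.
\end{cor}

\begin{proof}
Let $r=1$. The index theorem provides a harmonic spinor $\zeta$, which we normalize by $\sup|\zeta|=1$. Elliptic estimates give $\|\zeta\|_{C^5}\le C$, and \eqref{eq:bianchi} gives $\|\nabla\zeta\|_2^2\le\varepsilon\mu/4$. By the inequalities of Kato and Poincar\'e, $|\zeta|$ is within $L^2$ distance $\varepsilon^{1/2}$ of a constant. Since $|\zeta|$ is uniformly Lipschitz and attains the value $1$, we get $|\zeta|\ge\frac12$ for small $\varepsilon$. The pair $(g,\zeta/|\zeta|)$ is then regular at a universal scale and has energy at most $C\varepsilon\mu$. Theorem \ref{thm:B}(b) applies.
\end{proof}

\end{document}
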